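\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{examples}[thm]{Examples}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Yr}{Y_{\mathrm{reg}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{A Tits alternative for tame dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a tame action of a group $G$ on a totally disconnected compact space admits an invariant probability measure, unless $G$ contains a nonabelian free subgroup. The same alternative holds on any compact space whose points are uniformly separated by an invariant tame family of functions. This covers expansive tame systems, as well as actions on dendrons, on the circle and on projective spaces. It follows that a group definable in an NIP structure is definably amenable or contains a nonabelian free subgroup. For arbitrary tame actions we show that an invariant measure exists whenever $G$ satisfies a law, but that the alternative itself fails: some group without nonabelian free subgroups has a null action on the Hilbert cube with no invariant measure.
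\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and preliminaries}

A group of homeomorphisms of the circle, a group of homeomorphisms of a dendrite, and a group of projective transformations over a local field obey the same alternative: either the group preserves a probability measure, or it contains the free group $F_2$. These actions share another feature, for all of them are tame. The purpose of this work is to determine to what extent tameness alone is responsible for the alternative.

Groups are discrete and act by homeomorphisms on nonempty compact Hausdorff spaces. We write $P(X)$ for the space of Radon probability measures on $X$, and an \emph{invariant measure} is always an element of $P(X)$. Following Rosenthal \cite{Ro74}, a sequence of real functions $f_n$ on $X$ is \emph{independent} if, for some $a<b$ and all disjoint finite sets $I,J\subset\N$, there is a point at which $f_i<a$ for $i\in I$ and $f_j>b$ for $j\in J$. A bounded family of functions is \emph{tame} when it contains no independent sequence. A system $(G,X)$ is \emph{tame} when $fG=\{f\circ g:g\in G\}$ is tame for every $f\in C(X)$. Null systems, that is, systems with zero topological sequence entropy, are tame \cite{KL}.

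Glasner and Megrelishvili \cite{GM12} proved that $(G,X)$ is representable on a Banach space not containing $l_1$, and is therefore tame, as soon as some $G$-invariant tame family in $C(X)$ separates points. In \cite{GM19} they applied this criterion to the monotone functions on a dendron. These functions do more than separate points: they send any two given points to $0$ and $1$. We give this property a name.

\begin{defin}\label{d:sharp}
A system $(G,X)$ is \emph{sharply tame} if there are a $G$-invariant tame family $\F\subset C(X)$ and $c>0$ such that, for all distinct $x,x'\in X$, some $f\in\F$ satisfies $|f(x)-f(x')|>c$.
\end{defin}

Like tameness, sharp tameness passes to subgroups and to subsystems. Every expansive tame system is sharply tame (see Examples \ref{e:sharp}). Our main result is the following.

\begin{thm}\label{t:main}
Suppose that $(G,X)$ is tame and $X$ is totally disconnected, or that $(G,X)$ is sharply tame. Then $X$ carries an invariant measure or $G$ contains $F_2$.
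\end{thm}

The problem of von Neumann, whether every nonamenable group contains $F_2$, has a negative answer \cite{Ol}. Theorem \ref{t:main} shows that the answer becomes positive when the pieces of a paradoxical decomposition are required to have finite VC-dimension (Corollary \ref{c:VC}). In model theory this reads as follows.

\begin{cor}\label{c:NIP}
A group definable in an NIP structure is definably amenable or contains $F_2$.
\end{cor}

The next two theorems describe what remains true for arbitrary tame systems.

\begin{thm}\label{t:law}
If $G$ satisfies a nontrivial law, then every tame $G$-system carries an invariant measure.
\end{thm}

\begin{thm}\label{t:example}
There is a $2$-generated group which does not contain $F_2$ and which has a null, hence tame, action on the Hilbert cube with no invariant measure.
\end{thm}

Theorem \ref{t:law} applies to nonamenable groups such as the free Burnside groups of large odd exponent \cite{Ad}.

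We obtain Theorems \ref{t:main} and \ref{t:law} in a probabilistic form. A probability measure $\mu$ on a countable group $G$ is \emph{generating} if its support generates $G$ as a semigroup. The $\mu$-\emph{random walk} is $w_n=g_1g_2\cdots g_n$, where the $g_i$ are independent with law $\mu$. No moment or symmetry condition is imposed.

\begin{thm}\label{t:random}
Let $G$ be countable and let $(G,X)$ be a tame system with no invariant measure. Let $w_n,w_n'$ be independent $\mu$-random walks, where $\mu$ is generating.
\begin{enumerate}
\item For every nontrivial word $u\in F_2$ we have $\PP(u(w_n,w_n')=e)\to0$.
\item If $X$ is totally disconnected or $(G,X)$ is sharply tame, then the probability that $w_n,w_n'$ freely generate a free group tends to $1$.
\end{enumerate}
\end{thm}

The alternative for projective actions goes back to Tits \cite{Ti}, and for the circle it is due to Margulis \cite{Mar}. For dendrites see Duchesne and Monod \cite{DM} and \cite[Section 5]{GM19}. It was extended to minimal actions on totally regular curves by Shi, Xu and Ye \cite{SXY}, and recently to regular curves by Shi, Wang and Yu \cite{SWY}, who also credit a manuscript of Xu. Versions for certain groups of homeomorphisms of the Cantor set, whose actions need not be tame, appear in \cite{MM,GV2}. Freeness of random subgroups was proved for linear groups by Aoun \cite{Ao}, and for the circle by Gilabert Vio \cite{GV1} and Choi \cite{Ch}. Each of these works depends on the geometry of the space in question. In the general theory of tame systems much is known once an invariant measure is given \cite{Gl18,CS,HK}. As far as we are aware, no algebraic condition going beyond amenability was known to provide one.

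Here is the idea of the proof. A minimal tame system without an invariant measure has a nontrivial boundary $Z\subset P(X)$. Tameness implies that a random element of $G$ maps a $\delta$-ball of $Z$ into an $\ep$-ball, where $\delta$ may be much smaller than $\ep$. This is enough to play ping-pong for any fixed number of moves. To play forever we show that small balls are contracted to points. If they are not, then a martingale argument shows that any finitely many open sets can be moved simultaneously so as to accumulate on one and the same nondegenerate set. A single member of $\F$ then splits all of them, and repeating this produces an independent sequence. Since $\F$ lives on $X$ and not on $Z$, the argument has to be carried out in a compact group extension of $Z$.

Section \ref{s:stat} treats stationary measures, and Section \ref{s:model} constructs the extension. The contraction property is established in Section \ref{s:contr}, and Theorems \ref{t:main}, \ref{t:law} and \ref{t:random} are deduced in Section \ref{s:free}. Section \ref{s:example}, which can be read separately, contains the proof of Theorem \ref{t:example}. Applications are collected in the last section.

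\section{Stationary measures on tame systems}\label{s:stat}

By Rosenthal's dichotomy \cite{Ro74}, a bounded family of continuous functions on a compact space is tame if and only if each of its sequences has a pointwise convergent subsequence. Consequently finite unions of tame families are tame, and the functions $f$ for which $fG$ is tame form a closed subalgebra of $C(X)$.

In Sections \ref{s:stat}--\ref{s:contr} the group $G$ is countable, $\mu$ is a generating measure, and all systems are metrizable. The enveloping semigroup $E(G,X)$ is the closure of the image of $G$ in $X^X$.

\begin{lem}\label{l:tame}
Let $G$ act on a compact metric space $(X,d)$.
\begin{enumerate}
\item $X$ is tame if and only if every sequence in $G$ has a subsequence which converges pointwise on $X$. In that case $P(X)$ is tame as well.
\item If $X$ is tame, then every $p\in E(G,X)$ is of Baire class $1$, and so has a point of continuity.
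\item If $X$ is tame and $f\in C(X)$, then the norm closed convex hull of $fG$ is a tame family.
\item If $g_n\in G$ converge pointwise on $X$ and $\ep>0$, then some nonempty open set $V$ satisfies $\diam g_nV\le\ep$ for all large $n$.
\end{enumerate}
\end{lem}

\begin{proof}
Claim (1) follows from Rosenthal's dichotomy, a diagonal argument and dominated convergence. Claim (2) is proved in \cite{GMU}. Claim (3) is the fact that the closed convex hull of a weakly precompact set is weakly precompact \cite[p.~377]{Ro77}. For (4), by Baire's theorem one of the closed sets $\{x:d(g_nx,g_Nx)\le\ep/3\text{ for all }n\ge N\}$ has nonempty interior. Choose $V$ inside it with $\diam g_NV\le\ep/3$.
\end{proof}

A measure $\nu\in P(X)$ is \emph{stationary} if $\nu=\sum_g\mu(g)g\nu$. Such a measure is quasi-invariant, and it remains stationary after conditioning on an invariant set. Every limit point of the Ces\`aro averages of $\mu^{*n}*\nu_0$, where $\nu_0\in P(X)$, is stationary.

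Let $\om=(g_1,g_2,\dots)$ have law $\PP=\mu^{\N}$, and let $\sigma$ be the shift. We use the basic facts of boundary theory (\cite{Fu,GR}; see \cite[Chapter 2]{BQ}). For a stationary $\nu$ the \emph{limit measures} $\nu_\om=\lim w_n\nu$ exist almost surely, and
\begin{equation}\label{e:limit}
\nu=\int\nu_\om\,d\PP,\qquad \nu_\om=w_n\nu_{\sigma^n\om},\qquad
\nu_\om=\lim_n w_ng\nu\quad(g\in G).
\end{equation}
Forming limit measures commutes with continuous $G$-maps.

\begin{lem}\label{l:together}
Let $\nu$ be a stationary measure on a metric system $X$, not necessarily tame. For almost every $\om_*$ there is a sequence $h_n\in G$ such that $h_ng\nu_\om\to\nu_{\om_*}$ for all $g\in G$ and almost every $\om$.
\end{lem}

\begin{proof}
The law $\Theta$ of $\nu_\om$ is a stationary measure on $P(X)$, and $w_n\Theta$ is the conditional law of $\nu_\om$ given the first $n$ steps. By the martingale theorem, $w_n(\om_*)\Theta$ converges to the point mass at $\nu_{\om_*}$ for almost every $\om_*$. In other words, the maps $w_n(\om_*):P(X)\to P(X)$ converge in $\Theta$-measure to the constant $\nu_{\om_*}$. Take a subsequence which converges almost everywhere, and use the quasi-invariance of $\Theta$.
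\end{proof}

The next proof rests on pointwise convergence of ergodic averages along a subsequence, a device familiar for tame cascades (compare \cite{Rom}).

\begin{lem}\label{l:unique}
A minimal tame system has a unique stationary measure, and this measure has full support.
\end{lem}

\begin{proof}
Every stationary measure has invariant, hence full, support. Fix $f\in C(X)$ and put $f_n(x)=\frac1n\sum_{k<n}\EE f(w_kx)$. By Lemma \ref{l:tame}(3), a subsequence of $f_n$ converges pointwise. Its limit $\varphi$ has a point of continuity $x_0$. Let $\nu$ be an extreme stationary measure. By the ergodic theorem $\varphi=\nu(f)$ holds $\nu$-almost everywhere, hence on a dense set. Thus $\nu(f)=\varphi(x_0)$ does not depend on $\nu$, and the Krein--Milman theorem finishes the proof.
\end{proof}

A \emph{boundary} is a minimal system $Z$ which is strongly proximal; that is, the orbit closure of every element of $P(Z)$ contains a point mass. The following argument is that of Guivarc'h and Raugi \cite{GR}, with Baire class $1$ maps in place of quasi-projective transformations.

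\begin{lem}\label{l:boundary}
Let $(Z,\rho)$ be a tame boundary with more than one point, and let $\eta$ be its stationary measure.
\begin{enumerate}
\item Almost surely $\eta_\om$ is the point mass at some $z(\om)\in Z$.
\item $\eta$ has no atoms, and $\sup_g\eta(gC)=1$ for every Borel set $C$ with $\eta(C)>0$.
\item $\frac1n\sum_{k<n}\EE\rho(w_kz,w_kz')\to0$ for all $z,z'\in Z$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $p$ be the pointwise limit of a subsequence of $w_n(\om)$. By \eqref{e:limit}, $p_*(g\eta)=\eta_\om$ for every $g$. Let $z$ be a point of continuity of $p$, and choose $g_k$ with $g_k\eta\to\delta_z$. Then $\eta_\om=p_*(g_k\eta)\to\delta_{p(z)}$.

(2) The atoms of largest mass would form a finite invariant set, which is impossible. Moreover, $w_n\eta(C)$ is the conditional probability of $z(\om)\in C$ given the first $n$ steps. So it tends to $1$ with probability $\eta(C)$.

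(3) Both marginals of a stationary measure on $Z\times Z$ equal $\eta$. By (1), its limit measures are the point masses at $(z(\om),z(\om))$. Hence every such measure is carried by the diagonal.
\end{proof}

\section{Boundaries, compact extensions and regularity}\label{s:model}

In this section and the next, $(X,d)$ is a minimal tame system with no invariant measure.

\subsection{A space of measurable maps}
Let $M$ be a compact metrizable group, with normalized Haar measure $|\cdot|$. Let $L_0(M,X)$ be the space of Borel maps $M\to X$ modulo null sets, with the metric
\[
\rho(y,y')=\int_M d(y(k),y'(k))\,dk
\]
of convergence in measure. It carries the commuting actions
\[
(gy)(k)=g(y(k)),\qquad (ym)(k)=y(mk)\qquad(g\in G,\ m\in M),
\]
the second of which is isometric. The following proposition is a measure theoretic relative of Glasner's structure theorem \cite{Gl18}.

\begin{prop}\label{p:model}
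There are a compact metrizable group $M$ and a compact set $Y\subset L_0(M,X)$, invariant under $G$ and $M$, such that $(G,Y)$ is minimal and tame, $M$ acts freely on $Y$, and $Z=Y/M$ is a boundary with more than one point.
\end{prop}

\begin{proof}
Every compact convex $G$-space contains a boundary \cite[Chapter III]{Gl76}. Choose a boundary $Z\subset P(X)$. It is tame, and it is not a point. Fix $z_0\in Z$. Consider the Borel maps $X\to X$ modulo $z_0$-null sets, with the metric $\int d(px,qx)\,dz_0(x)$, and let $Y_0$ be the closure of the image of $G$ in this space.

Call the pointwise limit on $X$ of a sequence from $G$ a \emph{limit map}. By Lemma \ref{l:tame}(1), $Y_0$ is compact and each of its elements is represented by a limit map. If $g_n\to q$ pointwise, then $g_np\to q\circ p$ for every $p\in Y_0$. Thus $(G,Y_0)$ is tame, and $q\circ p\in\overline{Gp}$. The formula $\pi(p)=p_*z_0$ defines a continuous $G$-map of $Y_0$ onto $Z$.

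Put $M=\pi^{-1}(z_0)$. For $m\in M$, the map $p\mapsto p\circ m$ is a well defined isometry of $Y_0$ into itself, and it commutes with $G$. Approximating $p$ by elements of $G$, we see that $p\circ m$ is jointly continuous. So $M$ is a compact topological monoid. An isometry of a compact metric space into itself is onto. Hence every element of $M$ has a left inverse, and $M$ is a compact group.

Let $p\in Y_0$. As $Z$ is minimal, there is a limit map $q$ with $q\circ p\in M$. Let $q'$ be a limit map representing $(q\circ p)^{-1}$, and put $t=q'\circ q$. Then $t\circ p=\id$ in $Y_0$. It follows that $\id\in\overline{Gp}$, so $Y_0$ is minimal. It also follows that $p\circ m=p$ implies $m=\id$. Suppose that $\pi(p')=\pi(p)$. Then $m=t\circ p'$ belongs to $M$. Since $p\circ t$ is the identity $\pi(p)$-almost everywhere, $p\circ m=p'$. Thus $M$ acts freely and $Y_0/M=Z$.

Next we check that $M$ acts ergodically on $(X,z_0)$. Let $D$ be $M$-invariant modulo null sets, with $z_0(D)>0$. The formula
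\[
\psi(\pi(p))=p_*(z_0|_D)/z_0(D)
\]
defines a continuous $G$-map $\psi:Z\to P(X)$. Let $\eta$ be the stationary measure of $Z$. The measures $\int z\,d\eta(z)$ and $\int\psi(z)\,d\eta(z)$ are stationary on $X$, so they coincide by Lemma \ref{l:unique}. By Lemma \ref{l:boundary}(1) their limit measures are $z(\om)$ and $\psi(z(\om))$. Hence $\psi(z)=z$ almost everywhere, and therefore everywhere. Taking $z=z_0$ gives $z_0(D)=1$.

By Mackey's theorem \cite{Mac}, the action of $M$ on the measure algebra of $z_0$ comes from a Borel action on a standard probability space. An ergodic action of a compact group is carried by one orbit. Hence there is a Borel map $\theta:M\to X$, sending Haar measure to $z_0$, such that for each $m$ we have $\theta(mk)=m(\theta(k))$ for almost all $k$. The map $p\mapsto p\circ\theta$ embeds $Y_0$ into $L_0(M,X)$ isometrically and respects both actions. Let $Y$ be its image.
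\end{proof}

We fix $M$, $Y$ and the quotient map $\pi:Y\to Z$. The quotient metric on $Z$ is also denoted by $\rho$. Then $\pi$ maps the open ball $B(y,\delta)$ onto $B(\pi y,\delta)$. Let $\eta$ and $z(\om)$ be as in Lemma \ref{l:boundary}. The $M$-invariant lift $\tilde\eta$ of $\eta$ is the unique stationary measure on $Y$. Its limit measure $\tilde\eta_\om$ is $M$-invariant, so it is the Haar measure of the fiber over $z(\om)$.

For $r>0$ put
\[
W_r=\{m\in M:\rho(y,ym)<r\text{ for all }y\in Y\}.
\]
This is an open, symmetric, conjugation invariant neighborhood of $e$. By freeness and compactness,
\begin{equation}\label{e:free}
\rho(y_n,y_nm_n)\to0\quad\text{implies}\quad m_n\to e.
\end{equation}

\subsection{Proximal tuples and expanded balls}
The \emph{spread} of a finite tuple $(y_i)$ in $Y$ is $\inf_g\diam\{gy_i\}$. The tuple is \emph{proximal} if its spread is $0$. The spread does not change when one element of $G$, or of $M$, is applied to all the entries.

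\begin{lem}\label{l:align}
For every $r>0$ there is $\delta>0$ with the following property. If a finite tuple $(y_i)$ has spread less than $\delta$, then there are $m_i\in W_r$, with $m_1=e$, such that $(y_im_i)$ is proximal.
\end{lem}

\begin{proof}
Every finite subset of $Z$ can be contracted to a point. By compactness, there is $p\in E(G,Y)$ such that $\pi\circ p$ is constant. By \eqref{e:free}, choose $\ep>0$ so that $\rho(y,ym)<\ep$ implies $m\in W_r$. By Lemma \ref{l:tame}(2) there is a nonempty open set $V$ with $\diam pV<\ep$. Let $\delta$ be a Lebesgue number of the cover of $Y$ by the translates of $V$.

If the spread of $(y_i)$ is less than $\delta$, some $g$ moves all the $y_i$ into $V$. Write $pgy_1=(pgy_i)m_i$; then $m_i\in W_r$. As $p$ commutes with $M$, the point $pg(y_im_i)$ does not depend on $i$.
\end{proof}

\begin{lem}\label{l:thin}
Fix $\ep>0$ and let $D(g,\delta)=\pi\{y\in Y:\diam gB(y,\delta)>\ep\}$. Then
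\[
\lim_{\delta\to0}\ \sup_{g\in G}\ \eta(D(g,\delta))=0.
\]
\end{lem}

\begin{proof}
The set in braces is open and $M$-invariant. There is $\delta_0>0$ such that $D(g,\delta_0)\ne Z$ for all $g$, because a sequence with $D(g_n,1/n)=Z$ would contradict parts (1) and (4) of Lemma \ref{l:tame}.

Suppose that $\delta_n\to0$ and that the sets $D_n=D(g_n,\delta_n)$ have measure at least $\alpha>0$. We may assume that their closures converge in the Hausdorff metric to a set $C$. Then $\eta(C)\ge\alpha$. Since $\eta$ has full support, Lemma \ref{l:boundary}(2) gives $h\in G$ such that $hC$ is $\delta_0/2$-dense in $Z$. Hence, for large $n$, the set $h\pi^{-1}(D_n)$ is $3\delta_0/4$-dense in $Y$. By uniform continuity of $h$, for large $n$ every $\delta_0$-ball of $Y$ contains a set $hB(y,\delta_n)$ with $\pi y\in D_n$. This means that $D(g_nh^{-1},\delta_0)=Z$, a contradiction.
\end{proof}

\subsection{Regular points}
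We need to transfer open sets from $X$ to $Y$. For an open set $U\subset X$, let $U^\sharp$ consist of those $y\in Y$ for which there are neighborhoods $O$ of $y$ and $W$ of $e$ such that every $y'\in O$ satisfies $y'(k)\in U$ for almost all $k\in W$. Clearly $U^\sharp$ is open, and
\begin{equation}\label{e:sharp}
U_1^\sharp\cap\dots\cap U_n^\sharp\ne\emptyset\quad\text{implies}\quad U_1\cap\dots\cap U_n\ne\emptyset.
\end{equation}

\begin{lem}\label{l:regular}
There is a dense $M$-invariant set $\Yr\subset Y$ such that, for every $y\in\Yr$ and every open $U\subset X$, we have $yk\in U^\sharp$ for almost all $k\in y^{-1}(U)$.
\end{lem}

The first half of the proof is a version of the principle that tameness forces boundaries in a compact group to be null; see \cite{Si,FGJO}.

\begin{proof}
Let $\Gamma(y)\subset M\times X$ be the support of the image of Haar measure under $k\mapsto(k,y(k))$. We first show that, for every $y\in Y$, almost every fiber of $\Gamma(y)$ over $M$ is a singleton.

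Suppose not. Then there are open sets $A_0,A_1\subset X$ with disjoint closures for which the following holds. If $S_j=y^{-1}(A_j)$ and $N_j$ is the support of Haar measure restricted to $S_j$, then $N=N_0\cap N_1$ has positive measure.

Let $C\subset N$ have positive measure, fix $j$, and consider the closed set $T=\{m:|mC\cap S_j|=0\}$. The convolution $\varphi=1_T*1_C$ is continuous and nonnegative, and $\int_S\varphi=\int_T|mC\cap S|\,dm$ for every Borel set $S$. Taking $S=S_j$ shows that $\varphi$ vanishes on $N_j$. Taking $S=N$ then gives $\int_T|mC\cap N|\,dm=0$. But $|mC\cap N|>0$ for all $m$ near $e$. So almost every $m$ near $e$ lies outside $T$.

Thus, given finitely many subsets $C_i\subset N$ of positive measure, there is $m$ such that all the sets $\{k\in C_i:(ym)(k)\in A_j\}$ have positive measure. The $A_j$ are open and $ym\in\overline{Gy}$, so the same is true with some $gy$ in place of $ym$. By induction we find $g_1,g_2,\ldots\in G$ such that all the sets
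\[
\{k\in N:g_iy(k)\in A_{j_i}\text{ for }i\le n\},\qquad j_1,\dots,j_n\in\{0,1\},
\]
have positive measure. If $f\in C(X)$ equals $j$ on $A_j$, the sequence $f\circ g_i$ is independent. This contradicts tameness.

Now $y\mapsto\Gamma(y)$ is lower semicontinuous, being the support of a continuously varying measure. Its set $\Yr$ of continuity points is therefore residual, and it is $M$-invariant. Let $y\in\Yr$. For almost every $k\in y^{-1}(U)$ the fiber of $\Gamma(y)$ over $k$ is $\{y(k)\}$. For such $k$ there is a closed neighborhood $W$ of $e$ such that $\Gamma(y)$ misses $kW\times(X\setminus U)$. The same holds for $\Gamma(y')$ when $y'$ is near $y$, and then $y'k$ takes values in $U$ almost everywhere on $W$. Hence $yk\in U^\sharp$.
\end{proof}

\section{Random walks on sharply tame systems are contracting}\label{s:contr}

\subsection{Small stationary random sets}
Let $\widehat Y$ be the compact metrizable space of pairs $(y,K)$, where $K\subset Y$ is closed and $y\in K$. Both $G$ and $M$ act on it. Let $\mathcal N\subset\widehat Y$ be the set of pairs for which $\pi K$ has more than one point. It is open and invariant under both groups. The next proposition is the heart of the paper.

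\begin{prop}\label{p:key}
Suppose that $X$ is sharply tame. Let $\Lambda_n$ be $M$-invariant stationary measures on $\widehat Y$ such that $\Lambda_n(\diam K>\ep)\to0$ for every $\ep>0$. Then $\Lambda_n(\mathcal N)\to0$.
\end{prop}

\begin{proof}
Suppose not. Passing to a subsequence and conditioning on $\mathcal N$, we may assume that $\Lambda_n(\mathcal N)=1$ for all $n$.

Let $\F$ and $c$ be as in Definition \ref{d:sharp}. We may assume that $\F=-\F$. Let $\mathcal S$ be the $G$-invariant collection of all pairs of nonempty open sets of the form
\[
(U^0,U^1)=\bigl(\{f<qc/2\},\ \{f>(q+1)c/2\}\bigr),\qquad f\in\F,\ q\in\Z.
\]
The sets $U^0\times U^1$ cover the complement of the diagonal in $X\times X$, and countably many of them suffice. Only finitely many values of $q$ occur. Since $\F$ is tame, there is therefore no sequence $(U_n^0,U_n^1)$ in $\mathcal S$ for which all the intersections $U_1^{j_1}\cap\dots\cap U_n^{j_n}$ are nonempty.

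Call open sets $O_1,\dots,O_s\subset Y$ \emph{aligned} if $O_1\times\dots\times O_s$ contains a proximal tuple.

\medskip\noindent\textbf{Claim.} \emph{If $O_1,\dots,O_s$ are aligned, then for some $(U^0,U^1)\in\mathcal S$ the $2s$ sets $O_i\cap(U^j)^\sharp$ are aligned.}
\medskip

Starting with the single set $Y$, and using the Claim repeatedly together with \eqref{e:sharp}, we obtain a sequence in $\mathcal S$ of the kind just excluded. So it suffices to prove the Claim.

\medskip\noindent\emph{Step 1. There are $r>0$ and nonempty open sets $B_i\subset Z$ such that every tuple in $B_1\times\dots\times B_s$ has a proximal lift $(y_i)$ with $B(y_i,5r)\subset O_i$.}

Choose a proximal tuple $(\bar y_i)$ and $r>0$ with $B(\bar y_i,7r)\subset O_i$. Put $W=W_r$, and let $\delta$ be given by Lemma \ref{l:align}. There are $g\in G$ and open sets $N_i$, with $\bar y_i\in N_i\subset B(\bar y_i,r)$, such that $\diam g(\bigcup N_i)<\delta$. Let $B_i=\pi N_i$. Given a tuple in $\prod B_i$, lift it to $\prod N_i$ and apply Lemma \ref{l:align}.

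\medskip\noindent\emph{Step 2. A conditioned stationary measure.}

Call a closed set $K\subset Y$ \emph{visible} if there is a proximal pair $(v^0,v^1)\in K\times KW$ such that $v^0(k)\ne v^1(k)$ for a set of $k\in W$ of positive measure. The set $\mathcal V$ of pairs $(y,K)$ with $K$ visible is $G$-invariant. It is analytic, hence universally measurable.

Let $(y,K)\in\mathcal N$ with $\diam K<\delta$. By Lemma \ref{l:align} there is a proximal pair $(v^0,v^1)\in K\times KW$ with $\pi v^0\ne\pi v^1$. The set $\{k:v^0(k)\ne v^1(k)\}$ has positive measure; let $k_0$ belong to the support of Haar measure restricted to it. If $m\in k_0W$, then $mW$ is a neighborhood of $k_0$. As $KWm=KmW$, the pair $(v^0m,v^1m)$ shows that $Km$ is visible. By $M$-invariance and Fubini's theorem,
\[
\Lambda_n(\mathcal V)\ge|W|\,\Lambda_n(\diam K<\delta)\ge|W|/2
\]
for large $n$. Put $\tau=|W|/(2s)$. Conditioning $\Lambda_n$ on $\mathcal V$, with $n$ large enough, we obtain a stationary measure $\Lambda$ such that
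\begin{equation}\label{e:small}
\Lambda(\mathcal V)=1,\qquad\Lambda(\diam K\ge r)<\tau\min_i\eta(B_i).
\end{equation}

\medskip\noindent\emph{Step 3. Bringing limit measures together.}

The $Y$-marginal of $\Lambda$ is stationary, so it equals $\tilde\eta$. Hence almost surely the $Y$-marginal of $\Lambda_\om$ is the Haar measure of the fiber over $z(\om)$. Also $\Lambda_\om(\mathcal V)=1$ almost surely. All the points $\om$ chosen below are taken to have these two properties.

Apply Lemma \ref{l:together} to $\Lambda$, obtaining $\om_*$ and $(h_n)$, and put $\lambda_*=\Lambda_{\om_*}$. We may assume that $h_n$ converges pointwise on $Y$. By \eqref{e:small} and Markov's inequality, for each $i$ we can choose $\om_i$, with $z(\om_i)\in B_i$, such that $\lambda_i=\Lambda_{\om_i}$ satisfies
\[
\lambda_i(\diam K\ge r)<\tau,\qquad h_ng\lambda_i\to\lambda_*\quad(g\in G).
\]
Let $(y_i)$ be the proximal lift of $(z(\om_i))$ provided by Step 1.

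For $l\in\N$, Lemma \ref{l:tame}(4) gives a nonempty open set $V_l\subset Y$ with $\diam h_nV_l\le1/l$ for all large $n$. Since $(y_i)$ is proximal and $Y$ is minimal, some $g_l$ moves all the $y_i$ into $V_l$. Put $t_l=h_{n_l}g_l$, with $n_l$ sufficiently large. After passing to a subsequence, there is $y_*\in Y$ such that
\begin{equation}\label{e:both}
t_l\lambda_i\to\lambda_*,\qquad t_ly_i\to y_*\qquad(i=1,\dots,s).
\end{equation}
In particular, the $Y$-marginal of $\lambda_*$ is the Haar measure of $y_*M$.

\medskip\noindent\emph{Step 4. A common limit set.}

Let $\lambda_i'$ be the restriction of $\lambda_i$ to $\{\diam K<r\}$. We may assume that $t_l\lambda_i'$ converges for each $i$. Its limit $\lambda_i''$ is at most $\lambda_*$ and has mass greater than $1-\tau$. So the support of $\lambda_i''$ has $\lambda_*$-measure greater than $1-\tau$. On the other hand,
\[
\lambda_*\{(y,K)\in\mathcal V:y\in y_*W\}=|W|>s\tau.
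\]
Hence some point $(y_*m_*,K_*)$, with $m_*\in W$ and $K_*$ visible, lies in the supports of all the $\lambda_i''$. Thus there are points $(y_im_{i,l},K_{i,l})\in\widehat Y$, with $\diam K_{i,l}<r$, such that
\[
t_l(y_im_{i,l},K_{i,l})\to(y_*m_*,K_*)\qquad(i=1,\dots,s).
\]
By \eqref{e:both} and \eqref{e:free}, $m_{i,l}\to m_*$. Therefore $K_{i,l}\subset B(y_i,2r)$ for large $l$.

\medskip\noindent\emph{Step 5. Splitting.}

Let $(v^0,v^1)\in K_*\times K_*W$ witness that $K_*$ is visible. By Step 4, for large $l$ there are points $y_{i,l}^j\in B(y_i,3r)$ such that
\begin{equation}\label{e:conv}
t_ly_{i,l}^j\to v^j\qquad(i=1,\dots,s;\ j=0,1).
\end{equation}
By density we may take them in $\Yr$. Since $(v^0,v^1)$ is proximal, the spread of the $2s$-tuple $(y_{i,l}^j)_{i,j}$ tends to $0$ as $l\to\infty$. By Lemma \ref{l:align} we may multiply its entries by elements of $W_{r_l}$, where $r_l\to0$, so that it becomes proximal for all large $l$. The new entries, denoted by the same letters, lie in $\Yr\cap B(y_i,4r)$ and still satisfy \eqref{e:conv}.

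Choose $(U^0,U^1)\in\mathcal S$ such that $\{k\in W:v^0(k)\in U^0,\ v^1(k)\in U^1\}$ has positive measure. The sets $U^j$ are open and \eqref{e:conv} is convergence in measure. So, for a fixed large $l$, the set
\[
\{k\in W:\ y_{i,l}^j(k)\in t_l^{-1}U^j\ \text{ for all }i,j\}
\]
has positive measure. By Lemma \ref{l:regular} it contains an element $k$ with $y_{i,l}^jk\in(t_l^{-1}U^j)^\sharp$ for all $i,j$. The points $y_{i,l}^jk$ form a proximal tuple, and $y_{i,l}^jk\in B(y_i,5r)\subset O_i$. Thus the pair $(t_l^{-1}U^0,t_l^{-1}U^1)\in\mathcal S$ satisfies the Claim.
\end{proof}

\subsection{Contraction of balls}
Fix a base point $o\in Z$.

\begin{thm}\label{t:contr}
For all $\ep,\kappa>0$ there is $\delta>0$ such that
\[
\limsup_{n\to\infty}\ \sup_{z\in Z}\ \PP\bigl(w_nB(z,\delta)\not\subset B(w_no,\ep)\bigr)\le\kappa.
\]
If $X$ is sharply tame, then $\delta$ can be chosen independently of $\ep$.
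\end{thm}

\begin{proof}
Put
\[
b_n(\ep,\delta)=\int_Z\PP\bigl(\diam w_nB(z,\delta)>\ep\bigr)\,d\eta(z),\qquad
b(\ep,\delta)=\limsup_nb_n(\ep,\delta).
\]
As $\pi$ does not increase distances, Lemma \ref{l:thin} gives
\begin{equation}\label{e:weak}
\lim_{\delta\to0}\ \sup_nb_n(\ep,\delta)=0\qquad\text{for every }\ep>0.
\end{equation}
We claim that in the sharply tame case
\begin{equation}\label{e:strong}
\lim_{\delta\to0}\ \sup_{\ep>0}b(\ep,\delta)=0.
\end{equation}

Let $y$ have law $\tilde\eta$ and be independent of the walk. Let $\Lambda^\delta$ be a limit point of the Ces\`aro averages of the laws of $w_n(y,\overline{B(y,\delta)})$. This measure is stationary and $M$-invariant. The condition $\diam K>\ep$ is open, so Lemma \ref{l:thin} shows that $\Lambda^\delta(\diam K>\ep)\to0$ as $\delta\to0$. By Proposition \ref{p:key}, $\Lambda^\delta(\mathcal N)\to0$.

For every $\delta'>0$, the set $\{\diam\pi K\ge\delta'/2\}$ is closed and contained in $\mathcal N$. Hence $\inf_kb_k(\delta'/2,\delta)\le\Lambda^\delta(\mathcal N)$. Now $w_{n+k}$ has the law of $w_n'w_k$, with independent factors, and $w_kz$ has law $\eta$ when $z$ does. Therefore
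\[
b_{n+k}(\ep,\delta)\le b_k(\delta'/2,\delta)+b_n(\ep,\delta').
\]
Let $n\to\infty$, take the infimum over $k$, and let $\delta'\to0$. By \eqref{e:weak} we get $b(\ep,\delta)\le\Lambda^\delta(\mathcal N)$ for every $\ep$. This proves \eqref{e:strong}.

So there is $\delta_0$ with $b(\ep/2,\delta_0)<\kappa/2$, and in the sharply tame case $\delta_0$ does not depend on $\ep$. Let $z\in Z$, and let $z'$ have law $\eta$ and be independent of the walk. By Lemma \ref{l:boundary}(3) there is $k$ such that $w_kz$ and $w_ko$ both lie in $B(w_kz',\delta_0)$ with probability greater than $1-\kappa/2$. For a small enough open neighborhood $N_z$ of $z$, the same bound holds for the event $w_k(N_z\cup\{o\})\subset B(w_kz',\delta_0)$. Factoring the walk as before, we obtain
\[
\limsup_n\PP\bigl(\diam w_n(N_z\cup\{o\})>\ep/2\bigr)\le\kappa/2+b(\ep/2,\delta_0)<\kappa.
\]
Finitely many of the $N_z$ cover $Z$. Choose $\delta$ so that every $\delta$-ball lies in one of them. These choices depend only on $\delta_0$ and $\kappa$.
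\end{proof}

\begin{remark}\label{r:law}
In particular $\rho(w_nz,w_no)\to0$ in probability for every $z$. Integrating with respect to $\eta$, we see that the law of $w_no$ converges to $\eta$.
\end{remark}

\section{Free subgroups and laws}\label{s:free}

We first remove the countability and metrizability assumptions.

\begin{lem}\label{l:reduce}
Let $(G,X)$ be a tame system with no invariant measure.
\begin{enumerate}
\item Some finitely generated subgroup of $G$ has no invariant measure on $X$.
\item If $G$ is countable, then $X$ has a metrizable tame factor with no invariant measure. If $X$ is totally disconnected or sharply tame, this factor can be chosen sharply tame.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal A\subset C(X)$ have dense linear span. By compactness of $P(X)$ there are finitely many $f_i\in\mathcal A$ and $g_i\in G$ such that no $\nu\in P(X)$ satisfies all the equations $\nu(f_i\circ g_i)=\nu(f_i)$. This proves (1). Every probability measure on a factor lifts to $X$, so a factor on which all the $f_i$ are defined has no invariant measure.

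Let $G$ be countable. Every countable invariant subset of $C(X)$ defines a metrizable factor, and factors of tame systems are tame. In general, use the factor defined by $\bigcup_if_iG$. If $X$ is totally disconnected, let $\mathcal A$ consist of the indicators of clopen sets. Then $\bigcup_if_iG$ is a tame family of $\{0,1\}$-valued functions, and the factor is sharply tame.

If $X$ is sharply tame, with $\F$ and $c$ as in Definition \ref{d:sharp}, let $\mathcal A$ be the unital algebra generated by $\F$. Choose a countable invariant family $\F_0\subset\F$ such that the $f_i$ are polynomials in its members. Given a countable $\F_n\subset\F$, the pairs $(x,x')$ separated by $\F_n$ form a $\sigma$-compact set. So there is a countable invariant family $\F_{n+1}$, with $\F_n\subset\F_{n+1}\subset\F$, which separates each of these pairs by more than $c$. Use the factor defined by $\bigcup_n\F_n$.
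\end{proof}

\begin{proof}[Proof of Theorem \ref{t:random}]
Pass to the factor given by Lemma \ref{l:reduce}, and then to a minimal subset. We may thus assume that $X$ is minimal and metrizable, and in part (2) that it is sharply tame. Let $Z$ and $o$ be as above. The results of Section \ref{s:contr} apply to $\mu$, and also to the generating measure $\check\mu(g)=\mu(g^{-1})$.

Cut each walk in the middle, writing $w_n=a_1a_2$ and $w_n'=a_3a_4$. The four elements $a_i$ are independent. Each $a_i$ is a position of a $\mu$-random walk, and each $a_i^{-1}$ is distributed as a position of a $\check\mu$-random walk, at a time which tends to infinity with $n$. A nontrivial reduced word in $w_n,w_n'$ becomes a product $s_1s_2\cdots s_L$ of letters $a_i^{\pm1}$ in which \emph{adjacent letters have different indices} $i$.

Fix $\kappa>0$. The stationary measures of $\mu$ and $\check\mu$ on $Z$ have no atoms. By Remark \ref{r:law} there is $\ep>0$ such that each of the eight letters $s$ satisfies
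\begin{equation}\label{e:away}
\limsup_n\PP\bigl(o\in B(so,\ep)\bigr)\le\kappa.
\end{equation}

(1) Let $u(w_n,w_n')=s_1\cdots s_L$. Adjacent letters are independent. Using Theorem \ref{t:contr} repeatedly, with $z=s_{l+1}o$, choose positive numbers $\delta_1=\ep,\delta_2,\dots,\delta_L$ such that
\[
\limsup_n\PP\bigl(s_lB(s_{l+1}o,\delta_{l+1})\not\subset B(s_lo,\delta_l)\bigr)\le\kappa/L\qquad(1\le l<L).
\]
When all these inclusions hold, $s_1\cdots s_Lo\in B(s_1o,\ep)$. With \eqref{e:away} this gives $\limsup_n\PP(u(w_n,w_n')=e)\le2\kappa$.

(2) Take $\delta\le\ep$ as in the last assertion of Theorem \ref{t:contr}, for $\kappa$ and for both $\mu$ and $\check\mu$. Apply that theorem with $\delta$ itself in the role of $\ep$. For a letter $s$ put $U_s=B(so,\delta)$. There are $48$ ordered pairs $(s,t)$ of letters with different indices. Hence, with probability at least $1-57\kappa$ for large $n$, we have
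\[
o\notin U_s\ \text{ for every letter }s,\qquad sU_t\subset U_s\ \text{ for every such pair }(s,t).
\]
On this event, every product $s_1\cdots s_L$ as above sends $o$ into $U_{s_1}$, and so differs from $e$. Thus $w_n,w_n'$ freely generate a free group.

Since $\kappa$ is arbitrary, both parts follow.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:law}]
Suppose that there is no invariant measure. By Lemma \ref{l:reduce}(1) we may assume that $G$ is countable. Theorem \ref{t:main} then follows from Theorem \ref{t:random}(2). Every nontrivial law implies a nontrivial law in two variables, so Theorem \ref{t:law} follows from Theorem \ref{t:random}(1).
\end{proof}

\section{A null action of a group without free subgroups}\label{s:example}

We construct a quotient of $F_2=\langle a,b\rangle$ which acts on an average of copies of the boundary $\partial F_2$. Relations are imposed deep inside subgroups of finite index, where their cost is small. This principle also underlies the nonamenable torsion groups of Osin \cite{Os} and Schlage-Puchta \cite{SP}.

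\subsection{Erasing edges}
A \emph{labelled set} is a nonempty finite $F_2$-set $T$ with a map $c:F_2\times T\to F_2$ such that
\[
c(uv,t)=c(u,vt)c(v,t),\qquad c(s,t)\in\{s,e\}\quad\text{for }s\in\{a,b\}.
\]
We regard $(s,t)$ as an edge from $t$ to $st$, and call it \emph{erased} if $c(s,t)=e$. As $F_2$ is free, the set of erased edges can be prescribed arbitrarily. The \emph{defect} of $T$ is the number of erased edges divided by $|T|$. The \emph{kernel} of $T$ is the normal subgroup
\[
N(T)=\{u\in F_2:\ ut=t\text{ and }c(u,t)=e\text{ for all }t\in T\}.
\]

We shall use twice that finitely many nontrivial normal subgroups of a free group intersect nontrivially. Indeed, two of them with trivial intersection would commute and produce a copy of $\Z^2$.

\begin{lem}\label{l:erase}
Let $P_1,\dots,P_k$ be subgroups of $F_2$ of rank $2$, and let $\ep>0$. There is a labelled set $L$ of defect less than $\ep$ whose kernel meets every $P_i$ nontrivially.
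\end{lem}

\begin{proof}
Let $L$ be a finite quotient group of $F_2$, with the action by left multiplication. Let $n_i$ be the order of the image of $P_i$, and let $P_i'$ be the kernel of $P_i\to L$. By residual finiteness we can make all the $n_i$ as large as we wish.

If $2^\ell>n_i$, then two distinct positive words of length $\ell$ in a fixed basis of $P_i$ have the same image in $L$. So there is a nontrivial $r_i\in P_i'$ whose length in $a,b$ is at most $C\log n_i$, where $C$ does not depend on $L$. In each of the $|L|/n_i$ orbits of $P_i$ choose a point, and erase the edges of the closed path traced by $r_i$ from this point. Do so for every $i$. The defect is at most $C\sum_i(\log n_i)/n_i$, which is less than $\ep$ for a suitable $L$.

Let $c_L$ be the resulting cocycle. For $l\in L$, the map $c_L(\cdot,l):P_i'\to F_2$ is a homomorphism. Write $l=ul_0$, where $u\in P_i$ and $l_0$ is a point chosen for $P_i$. Then
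\[
c_L(ur_iu^{-1},l)=c_L(u,l_0)\,c_L(r_i,l_0)\,c_L(u,l_0)^{-1}=e.
\]
So each of these homomorphisms has a nontrivial kernel. The intersection of the kernels is nontrivial, and it lies in $N(L)$.
\end{proof}

\begin{lem}\label{l:extend}
Let $(T,c)$ be a labelled set, $P\le F_2$ a subgroup of rank $2$, and $\ep>0$. There is a labelled set $T'=T\times L$ such that:
\begin{enumerate}
\item the projection to $T$ is equivariant, and edges lying over erased edges are erased;
\item the defect of $T'$ exceeds that of $T$ by less than $\ep$;
\item $N(T)\subset N(T')$ and $N(T')\cap P\ne\{e\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Suitable powers of the two generators of $P$ generate a subgroup $P_0$ of rank $2$ which acts trivially on $T$. The maps $c_t=c(\cdot,t):P_0\to F_2$ are homomorphisms. Apply Lemma \ref{l:erase} to the images of those $c_t$ which are injective, obtaining $(L,c_L)$. Define
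\[
u(t,l)=(ut,c(u,t)l),\qquad c'(u,(t,l))=c_L(c(u,t),l).
\]
This makes $T\times L$ a labelled set, in which $(s,(t,l))$ is erased exactly when $(s,t)$ or $(s,l)$ is erased. Claims (1) and (2) follow, and clearly $N(T)\subset N(T')$. Whether or not $c_t$ is injective, $c_t^{-1}(N(L))$ is a nontrivial normal subgroup of $P_0$. The intersection of these subgroups over $t\in T$ is nontrivial and lies in $N(T')$.
\end{proof}

\subsection{The action}

\begin{proof}[Proof of Theorem \ref{t:example}]
Enumerate the subgroups of $F_2$ of rank $2$. Start with a single point and no erased edges, and apply Lemma \ref{l:extend} to these subgroups in turn. We obtain labelled sets $T_0\leftarrow T_1\leftarrow\cdots$, all of defect less than $1/2$, such that $N=\bigcup_nN(T_n)$ meets every subgroup of rank $2$ nontrivially. Hence $H=F_2/N$ does not contain $F_2$.

Let $T$ be the inverse limit of the $T_n$, and let $\lambda$ be the limit of the uniform measures; it is $F_2$-invariant. By Lemma \ref{l:extend}(1), the cocycles stabilize at every point and define a Borel cocycle $c:F_2\times T\to F_2$. The sets $R_s=\{t:c(s,t)=e\}$ satisfy $\lambda(R_a)+\lambda(R_b)\le1/2$. The formula
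\[
u(t,x)=(ut,c(u,t)x)
\]
defines a Borel action of $F_2$ on $T\times\partial F_2$ in which $N$ acts trivially.

Let $Q$ be the set of probability measures on $T\times\partial F_2$ with first marginal $\lambda$. It is compact, convex, metrizable and infinite dimensional. By Keller's theorem it is homeomorphic to the Hilbert cube. For a Borel set $S\subset T$ and a clopen set $A\subset\partial F_2$, put $f_{S,A}(\xi)=\xi(S\times A)$. This function is continuous on $Q$, because $S$ can be approximated in $\lambda$-measure by clopen sets. Each $c(u,\cdot)$ takes finitely many values, so $f_{S,A}\circ u$ is a finite sum of such functions. Thus $H$ acts on $Q$ by affine homeomorphisms.

\emph{There is no invariant measure on $Q$.} The barycenter of such a measure would be a fixed point $\xi\in Q$. Let $\nu$ be the marginal of $\xi$ on $\partial F_2$, and let $A_s$ be the set of infinite reduced words beginning with $s$. For $s\in\{a,b\}$, the sets $s^{-1}(T\times A_s)$ and $T\times s^{-1}A_s$ differ only over $R_s$. Also $s^{-1}A_s$ is the complement of $A_{s^{-1}}$. Hence
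\[
\nu(A_s)+\nu(A_{s^{-1}})\ge1-\lambda(R_s).
\]
Adding these inequalities for $s=a$ and $s=b$ gives $1\ge3/2$, which is absurd.

\emph{The action is null.} Call the set of ends lying on one side of an edge of the Cayley tree a \emph{half-space}. Translates of half-spaces are half-spaces, and $n$ half-spaces cut $\partial F_2$ into at most $n+1$ pieces. The functions $f=f_{S,A}$, with $A$ a half-space, separate the points of $Q$.

Suppose that $f\circ u_1,\dots,f\circ u_n$ are independent, with constants $\alpha<\beta$. Let $A_{i,t}$ be the fiber of $u_i^{-1}(S\times A)$ over $t$; it is empty or a half-space. For every choice of signs $\epsilon_i=\pm1$ there are $\xi,\xi'\in Q$ such that
\[
n(\beta-\alpha)\le\sum_i\epsilon_i\bigl(f(u_i\xi)-f(u_i\xi')\bigr)
\le2\int_T\max_{x\in\partial F_2}\Bigl|\sum_i\epsilon_i1_{A_{i,t}}(x)\Bigr|\,d\lambda(t).
\]
For fixed $t$, the maximum is taken over at most $n+1$ sums. Its average over all signs is at most $\sqrt{2n\log(2n+2)}$, by the usual subgaussian estimate. Thus $n$ is bounded in terms of $\beta-\alpha$.

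This shows at once that $Q$ is tame. It also shows that any two distinct points of $Q$ have neighborhoods whose independence sets, in the sense of \cite{KL}, are bounded in size. By \cite[Section 5]{KL} this is equivalent to nullness.
\end{proof}

\begin{remark}
By Theorem \ref{t:main}, the null system $(H,Q)$ is not a factor of any totally disconnected tame system, nor of any sharply tame system.
\end{remark}

\section{Some consequences of the alternative}

\subsection{Paradoxical decompositions and NIP groups}
Let $G$ act on a nonempty set $S$. Call $A\subset S$ \emph{tame} if the indicators of its translates form a tame family. This holds, in particular, when $\{gA:g\in G\}$ has finite VC-dimension.

\begin{cor}\label{c:VC}
If $G$ does not contain $F_2$, then the algebra of tame subsets of $S$ carries an invariant finitely additive probability measure. In particular, $S$ has no paradoxical decomposition into tame pieces.
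\end{cor}

\begin{proof}
Let $X$ be the Stone space of the algebra generated by the tame sets. The functions $f\in C(X)$ for which $fG$ is tame form a closed unital subalgebra which separates points. So $(G,X)$ is tame, and the tame sets do form an algebra. Apply Theorem \ref{t:main}.
\end{proof}

The usual paradoxical decomposition of $F_2$ has pieces whose translates form families of finite VC-dimension. Thus a group contains $F_2$ if and only if one of its subgroups has a paradoxical decomposition of this kind.

A definable group is \emph{definably amenable} if its definable subsets carry a left invariant finitely additive probability measure \cite{HPP,CS}.

\begin{proof}[Proof of Corollary \ref{c:NIP}]
The left translates of a definable set are uniformly definable. In an NIP structure they therefore have finite VC-dimension, and Corollary \ref{c:VC} applies.
\end{proof}

No saturation is needed here: the free subgroup is found among the points of the given structure. In the same way, a group of automorphisms of an NIP structure either contains $F_2$ or preserves a Keisler measure over that structure.

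\subsection{Minimal systems and fixed points}
Glasner \cite{Gl18} proved that a minimal metrizable tame system with an invariant measure is uniquely ergodic and almost automorphic. The latter means that it is an almost one-to-one extension of an equicontinuous system. In \cite[Section 6]{GM19} this is applied to amenable groups. Theorems \ref{t:main} and \ref{t:law} now give the following.

\begin{cor}
A minimal metrizable tame system $(G,X)$ is uniquely ergodic and almost automorphic in each of these cases:
\begin{enumerate}
\item $G$ satisfies a nontrivial law;
\item $G$ does not contain $F_2$, and $X$ is totally disconnected or sharply tame.
\end{enumerate}
\end{cor}

\begin{cor}
Let $G$ satisfy a nontrivial law and act by linear isometries on a Banach space $V$ not containing $l_1$. Then every nonempty invariant weak-star compact convex subset of $V^*$ contains a fixed point.
\end{cor}

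\begin{proof}
Such a set is a tame system \cite{GM12}. Take the barycenter of the measure given by Theorem \ref{t:law}.
\end{proof}

\subsection{Treelike spaces and other examples}

\begin{examples}\label{e:sharp}
The following systems are sharply tame.
\begin{enumerate}
\item Every action on a dendron. By \cite[Corollary 3.11 and Lemma 3.13]{GM19}, we can take for $\F$ the continuous monotone functions with values in $[0,1]$.
\item Every action by automorphisms on a compact median algebra of finite rank. Megrelishvili \cite{Me} shows that the continuous median preserving maps to $[0,1]$ form a tame family which separates points. Composition with nondecreasing continuous self-maps of $[0,1]$ makes the separation uniform.
\item Every expansive tame metric system. If $\ep$ is an expansivity constant, let $\F$ consist of the translates of the functions $d(\cdot,x_i)$, where $\{x_i\}$ is a finite $\ep/4$-net.
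\item Every action on the circle, and every linear action on a projective space over a local field. The full groups act $2$-transitively, hence expansively, so by (3) it suffices that they act tamely. For the circle see \cite[Theorem 2.3]{GM19}. A sequence of matrices has a subsequence which converges pointwise on projective space: normalize, pass to a limit, and repeat on the kernel of the limit.
\end{enumerate}
\end{examples}

Finally, consider a \emph{regular continuum}, that is, a compact connected space with a base of open sets having finite boundaries. Actions on such spaces are null \cite[Theorem 2.3]{GM19}. In the metrizable case the first conclusion below is contained in \cite{SWY}. The count in the proof is in the spirit of Seidler \cite{Se}.

\begin{cor}
Let $G$ act on a regular continuum $X$ with no invariant measure. Then $G$ contains $F_2$. If $G$ is countable, the conclusion of Theorem \ref{t:random}(2) holds.
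\end{cor}

\begin{proof}
A regular continuum is locally connected, so the connected open sets with finite boundary form a base. The Stone space of the algebra which they generate maps equivariantly onto $X$, and therefore has no invariant measure. It suffices to show that each such set $U$ is tame.

Let $|\partial U|=k$, and suppose that translates $U_0,U_1,\dots$ of $U$ are independent. By the $\Delta$-system lemma we may assume that any two of their boundaries meet in the same set. This set is disjoint from $U_0$. So inside the connected space $U_0$ the sets $U_1,\dots,U_n$ have pairwise disjoint boundaries, and they cut $U_0$ into $2^n$ nonempty pieces. Each of the at most $kn$ boundary points has a neighborhood which meets at most two pieces; join those pieces by an edge. Every other point has a neighborhood inside one piece. Since $U_0$ is connected, so is the resulting graph. Hence $2^n\le kn+1$, which fails for large $n$.
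\end{proof}

For tame systems the alternative thus holds in dimension zero and fails in infinite dimension. We do not know what happens in between.

\begin{question}
Suppose that $G$ has a tame action, with no invariant measure, on a compact metric space of finite topological dimension. Must $G$ contain $F_2$?
\end{question}

\begin{thebibliography}{99}

\bibitem{Ad} S. I. Adian, \emph{Random walks on free periodic groups}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{46} (1982), 1139--1149.

\bibitem{Ao} R. Aoun, \emph{Random subgroups of linear groups are free}, Duke Math. J. \textbf{160} (2011), 117--173.

\bibitem{BQ} Y. Benoist and J.-F. Quint, \emph{Random walks on reductive groups}, Springer, 2016.

\bibitem{CS} A. Chernikov and P. Simon, \emph{Definably amenable NIP groups}, J. Amer. Math. Soc. \textbf{31} (2018), 609--641.

\bibitem{Ch} I. Choi, \emph{Pivoting technique for the circle homeomorphism group}, arXiv:2504.02788.

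\bibitem{DM} B. Duchesne and N. Monod, \emph{Group actions on dendrites and curves}, Ann. Inst. Fourier \textbf{68} (2018), 2277--2309.

\bibitem{FGJO} G. Fuhrmann, E. Glasner, T. J\"ager and C. Oertel, \emph{Irregular model sets and tame dynamics}, Trans. Amer. Math. Soc. \textbf{374} (2021), 3703--3734.

\bibitem{Fu} H. Furstenberg, \emph{Boundary theory and stochastic processes on homogeneous spaces}, Proc. Sympos. Pure Math. \textbf{26} (1973), 193--229.

\bibitem{GV1} M. Gilabert Vio, \emph{Probabilistic Tits alternative for circle diffeomorphisms}, arXiv:2412.08779.

\bibitem{GV2} M. Gilabert Vio, \emph{Dynamical Tits alternative for groups of almost automorphisms of trees}, arXiv:2412.08784.

\bibitem{Gl76} S. Glasner, \emph{Proximal flows}, Lecture Notes in Math. \textbf{517}, Springer, 1976.

\bibitem{Gl18} E. Glasner, \emph{The structure of tame minimal dynamical systems for general groups}, Invent. Math. \textbf{211} (2018), 213--244.

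\bibitem{GM12} E. Glasner and M. Megrelishvili, \emph{Representations of dynamical systems on Banach spaces not containing $l_1$}, Trans. Amer. Math. Soc. \textbf{364} (2012), 6395--6424.

\bibitem{GM19} E. Glasner and M. Megrelishvili, \emph{Group actions on treelike compact spaces}, Sci. China Math. \textbf{62} (2019), 2447--2462.

\bibitem{GMU} E. Glasner, M. Megrelishvili and V. V. Uspenskij, \emph{On metrizable enveloping semigroups}, Israel J. Math. \textbf{164} (2008), 317--332.

\bibitem{GR} Y. Guivarc'h and A. Raugi, \emph{Fronti\`ere de Furstenberg, propri\'et\'es de contraction et th\'eor\`emes de convergence}, Z. Wahrsch. Verw. Gebiete \textbf{69} (1985), 187--242.

\bibitem{HK} D. M. Hoffmann and K. Krupi\'nski, \emph{On tame amenable flows and generalized Newelski's conjecture}, arXiv:2610.33830.

\bibitem{HPP} E. Hrushovski, Y. Peterzil and A. Pillay, \emph{Groups, measures, and the NIP}, J. Amer. Math. Soc. \textbf{21} (2008), 563--596.

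\bibitem{KL} D. Kerr and H. Li, \emph{Independence in topological and $C^*$-dynamics}, Math. Ann. \textbf{338} (2007), 869--926.

\bibitem{Mac} G. W. Mackey, \emph{Point realizations of transformation groups}, Illinois J. Math. \textbf{6} (1962), 327--335.

\bibitem{MM} D. Malicet and E. Militon, \emph{Random actions of homeomorphisms of Cantor sets embedded in a line and Tits alternative}, arXiv:2304.08070.

\bibitem{Mar} G. Margulis, \emph{Free subgroups of the homeomorphism group of the circle}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{331} (2000), 669--674.

\bibitem{Me} M. Megrelishvili, \emph{Tameness of actions on finite-rank median algebras}, arXiv:2601.01681.

\bibitem{Ol} A. Yu. Ol'shanskii, \emph{On the question of the existence of an invariant mean on a group}, Uspekhi Mat. Nauk \textbf{35} (1980), no. 4, 199--200.

\bibitem{Os} D. Osin, \emph{Rank gradient of torsion groups}, Bull. Lond. Math. Soc. \textbf{43} (2011), 10--16.

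\bibitem{Rom} A. V. Romanov, \emph{Ergodic properties of discrete dynamical systems and enveloping semigroups}, Ergodic Theory Dynam. Systems \textbf{36} (2016), 198--214.

\bibitem{Ro74} H. P. Rosenthal, \emph{A characterization of Banach spaces containing $l^1$}, Proc. Nat. Acad. Sci. U.S.A. \textbf{71} (1974), 2411--2413.

\bibitem{Ro77} H. P. Rosenthal, \emph{Point-wise compact subsets of the first Baire class}, Amer. J. Math. \textbf{99} (1977), 362--378.

\bibitem{SP} J.-C. Schlage-Puchta, \emph{A $p$-group with positive rank gradient}, J. Group Theory \textbf{15} (2012), 261--270.

\bibitem{Se} G. T. Seidler, \emph{The topological entropy of homeomorphisms on one-dimensional continua}, Proc. Amer. Math. Soc. \textbf{108} (1990), 1025--1030.

\bibitem{SWY} E. Shi, S. Wang and Y. Yu, \emph{Minimal sets of countable group actions on regular curves}, arXiv:2611.19898.

\bibitem{SXY} E. Shi, H. Xu and X. Ye, \emph{An alternative for minimal group actions on totally regular curves}, arXiv:2109.07160.

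\bibitem{Si} P. Simon, \emph{VC-sets and generic compact domination}, Israel J. Math. \textbf{218} (2017), 27--41.

\bibitem{Ti} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra \textbf{20} (1972), 250--270.

\end{thebibliography}

\end{document}
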